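\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}\newcommand{\oo}{\mathfrak o}\newcommand{\dd}{\mathfrak d}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nr}{\operatorname{nr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\eps}{\epsilon}\newcommand{\bs}{\backslash}

\begin{document}
\title[Sup-norms of newforms in the depth aspect]{Sup-norms of newforms in the depth aspect for compact arithmetic surfaces: beyond the exponent $1/5$}
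\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be an indefinite quaternion division algebra over $\Q$, split at a fixed odd prime $p$. We show that Maass newforms on $D^\times$ of level $N=p^n$ have sup-norm $O(N^{\frac15-\frac1{18080}+\eps})$. This improves the exponent $5/24$ of Hu and Saha.

The proof uses no amplifier. We split the newvector into localized vectors, control their squares by the norm of a ternary theta series, and convert that norm into character sums over a quaternion order. These are estimated by $p$-adic differencing and stationary phase.
\end{abstract}
\maketitle

\section{Introduction}
Fix a quaternion division algebra $D$ over $\Q$ that splits over $\R$, and let $d_D$ be its discriminant. For $(N,d_D)=1$, the norm one units of an Eichler order of level $N$ form a cocompact lattice $\Gamma_0^D(N)\subset\SL_2(\R)$. Consider a Hecke--Maass newform $f$ on $\Gamma_0^D(N)\bs\HH$ of weight $0$, trivial character and eigenvalue $\lambda$, with norm one for the invariant probability measure. The level aspect sup-norm problem asks how fast $\|f\|_\infty$ can grow with $N$. Its model is the bound $\lambda^{5/24+\eps}$ of Iwaniec and Sarnak \cite{IS} for fixed level. If $N_1$ is the least positive integer whose square is a multiple of $N$, the successive improvements on the easy bound $N^{1/2+\eps}$ read as follows:
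\begin{itemize}
\item $\|f\|_\infty\ll_{\lambda,\eps}N^{11/24+\eps}$ (Templier \cite{Te}, 2010);
\item $\|f\|_\infty\ll_{\lambda,\eps}N_1^{1/2+\eps}$ (Marshall \cite{Ma}, 2016);
\item $\|f\|_\infty\ll_{\lambda,\eps}N^{1/24+\eps}N_1^{5/12}$ (Saha \cite{Sa}, 2020);
\item $\|f\|_\infty\ll_{\lambda,p,\eps}N^{5/24+\eps}$ for $N=p^n$, $p$ odd (Hu and Saha \cite{HS}, 2020).
\end{itemize}

We work in the \emph{depth aspect}, where $N=p^n$ and $p$ is fixed. Here Marshall's result is the local bound $N^{1/4+\eps}$, and that of Hu and Saha is the exact counterpart of the Iwaniec--Sarnak theorem. Later work in this aspect includes the hybrid bounds of Assing and Toma \cite{AT} and the $L^4$-bound of Fischer \cite{Fi}, both for $\GL_2$, but we know of no published improvement of the exponent $5/24$.

\medskip
\textbf{Theorem A.} (see Theorem \ref{t:main}) \emph{Let $p\nmid 2d_D$ be prime. Every $L^2$-normalized Maass newform $f$ of eigenvalue $\lambda$ on $\Gamma_0^D(p^n)\bs\HH$ satisfies}
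\[\|f\|_\infty\ll_{D,\lambda,p,\eps}p^{n\left(\frac15-\frac1{18080}+\eps\right)}.\]

\begin{remark}
The theorem is unconditional. It falls short of the exponent $3/16$, which in the eigenvalue aspect follows from a conjectural lower bound for short sums of squared Hecke eigenvalues \cite{IS}, and it is far from the expected bound $N^\eps$. Our reduction would give $3/16$ if Proposition \ref{p:key} were known for bounded $\Delta$. That asks for square-root cancellation on average, which we cannot prove.
\end{remark}

Here is an outline of the proof. Factor $T=p^{\lfloor n/2\rfloor}$ as $K^2\Delta$. The newform is a normalized sum of about $K$ unit vectors $\varphi_\theta$, each an eigenvector for a compact open group, and it suffices to bound $\sum_\theta|\varphi_\theta|^2$. Since the representation is self-dual, $|\varphi_\theta|=|\varphi_{-\theta}|$. We may therefore bound $\sum_\theta c_\theta\varphi_{-\theta}\overline{\varphi_\theta}$ instead, at the price of unknown phases $c_\theta$. The test function for this sum lives near the trace zero quaternions rather than near the identity, and it is a pure tensor for the decomposition $D=\Q\oplus D^0$. Its theta kernel thus factors into a unary and a ternary theta series. The Rallis inner product formula expresses the norm of the latter through central values of standard $L$-functions, and hence through sums over \emph{all} points of a lattice in $D$. In contrast with an amplified pre-trace formula, no arithmetic condition is imposed on the reduced norm, so cancellation is accessible. A trivial estimate recovers $5/24$. One differencing step followed by Poisson summation gives $1/5$, and Weyl's inequality in the dual sum gives the rest.

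Several ingredients are borrowed. The use of $D=\Q\oplus D^0$ together with the Rallis formula comes from Nelson's work on quantum variance \cite{N1,N2}. Theta kernels were brought to the sup-norm problem by Steiner, Khayutin and Nelson; see \cite{KS,KNS}. Our vectors are squeezed versions of the $p$-adic microlocal lifts and minimal vectors of \cite{N0,HNS}, and localized vectors are applied to sup-norms of newforms in \cite{AT}. The gain from squaring such a vector parallels the conductor drop used by Blomer, Khan and Young \cite{BKY} for holomorphic forms. The differencing is the $q$-analogue of van der Corput's method, as in \cite{HB,Mi}.

We have not treated $p=2$, composite levels, other weights or nontrivial characters, and the constant $1/18080$ is not optimized.

\section{Preliminaries}
\subsection{Basic notations}
\subsubsection*{Groups}
Let $G=D^\times/Z$, let $\OO$ be a maximal order, and let $D^0$ be the trace zero subspace. At each split place $v$ we identify $D_v$ with $M_2(\Q_v)$, so that $\OO_v=M_2(\Z_v)$ if $v$ is finite. We put $a(y)=\left(\begin{smallmatrix}y&\\&1\end{smallmatrix}\right)$, and write $n(b)$, $\bar n(c)$ for the upper and lower unipotent matrices. The $p$-component of the standard character of $\A/\Q$ is $\psi$. Automorphic quotients carry probability measures, and $\vol(\Z_p)=1$.

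\subsubsection*{Parameters}
We may assume that $n$ is large. Choose powers $K,\Delta$ of $p$ with
\begin{equation}\label{e:par}
T:=p^{\lfloor n/2\rfloor}=K^2\Delta,\qquad \Delta\asymp T^{45/226},\qquad\text{so that}\qquad \rho:=K/\Delta^2\asymp\Delta^{1/90}.
\end{equation}

\subsubsection*{Asymptotic notation}
Implied constants may depend on $D,p,\lambda,\eps$. We write $A\lesssim B$ if $A\ll T^\eps B$ for each $\eps>0$. For real $x>0$, the symbol $O_p(x)$ denotes a $p$-adic quantity $y$ with $|y|_p\ll x$.

\subsection{Two counting bounds}
\begin{lemma}\label{l:count}
Let $\Lambda$ be a Euclidean lattice of rank $4$.
\begin{enumerate}
\item[(a)] Let $y_1,\dots,y_4$ be $\Z_p$-linear coordinates on $\Lambda\otimes\Z_p$, and $m_1,\dots,m_4$ powers of $p$. The number of $\gamma\in\Lambda$ with $\|\gamma\|\le Y$ and $m_i\mid y_i(\gamma)$ for all $i$ is $\ll_\Lambda\prod_i(1+Y/m_i)$.
\item[(b)] If $\Lambda\subset D$, the number of nonzero $\gamma\in\Lambda$ with $\|\gamma\|\le Y$ and $|\nr\gamma|_p\le1/m$ is $\ll_\Lambda Y^{4+\eps}/m$.
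\end{enumerate}
\end{lemma}
\begin{proof}
For (a), points of the ball are distinct modulo some $p^j\asymp1+Y$, and we count residue classes. For (b), $\nr\gamma$ is nonzero, so it takes $O(Y^2/m)$ values. Diagonalize $\nr$ over $\Q$ and fix two coordinates. What remains is an anisotropic binary form, which takes each value $O(Y^\eps)$ times in our range.
\end{proof}

\section{Local vectors}
Let $\kappa\in\Z_p$ have valuation $0$ or $1$. Write $[a,b,c,d]=\left(\begin{smallmatrix}a&b\\\kappa c&d\end{smallmatrix}\right)$, and let $\mathfrak A$ be the order defined by $a,b,c,d\in\Z_p$. The elements $\Xi=[0,1,1,0]$ and $\tau=a(-1)$ anticommute, and $\Xi^2=\kappa$. Put
\[\oo=\Z_p+\Delta\Z_p\Xi,\qquad J=\oo^\times+K\tau\oo,\qquad F(r_1,r_2)=\sum_{j\ge0}\frac{\kappa^j}{2j+1}\Big(\frac{r_2}{r_1}\Big)^{2j+1}.\]
Then $J$ is the unit group of the order $\oo+K\tau\oo$, and $\vol(J)\asymp(T\Delta)^{-1}$. With $r_\pm=r_1\pm\sqrt\kappa\,r_2$ we have $2\sqrt\kappa F=\log(r_+/r_-)$. Hence $r_1+r_2\Xi\mapsto F(r_1,r_2)$ is an isomorphism $\oo^\times/\Z_p^\times\to\Delta\Z_p$, taking $1+K^2\oo$ into $T\Z_p$. The projection $J\to(\oo/K^2\oo)^\times$ is multiplicative. So for $\mu\in\Z_p^\times$,
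\[\chi_\mu([a,b,c,d])=\psi\Big(\frac\mu T F\Big(\frac{a+d}2,\frac{b+c}2\Big)\Big)\]
is a character of $J$, trivial on scalars. We extend it by zero to $M_2(\Q_p)$.

Let $\pi_p$ be a generic irreducible unitary representation of $\mathrm{PGL}_2(\Q_p)$ of conductor $p^n$, in its $\psi$-Kirillov model. For $\theta\in(\Z/K\Z)^\times$ let $v_\theta$ be the indicator function of $T^{-1}\theta(1+K\Z_p)$. These vectors are orthogonal, $\sum_\theta v_\theta$ is a translate of the newvector, and $v_\theta=\pi_p(a_\theta)v_1$ with $a_\theta=a(\theta^{-1})$.

\begin{lemma}\label{l:vec}
For suitable $\kappa$ and $\mu$, the $(J,\chi_\mu)$-eigenspace of $\pi_p$ is $\C v_1$.
\end{lemma}
\begin{proof}
Put $T'=p^n/T$. Let $J_0$ consist of the $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\Z_p)$ with $K\mid a-d$, $T\mid Kb$, $T'\mid Kc$. The conditions $T\mid b$, $T'\mid c$ define a normal subgroup $J_1$ with abelian quotient. Since $K^2<p^n$, every twist of $\pi_p$ by a character of conductor dividing $K$ has conductor $p^n$ \cite[Proposition 3.4]{Tu} and trivial $L$-factor. Decomposing under $a(\Z_p^\times)$ and applying newform theory to these twists, we see that the $v_\theta$ form a basis of $\pi_p^{J_1}$.

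The group $n(K\Delta\Z_p)$ acts on the $v_\theta$ by the distinct characters $\psi(b\theta/T)$. So $v_1$ is a $J_0$-eigenvector, and $\bar n(c)\in J_0$ acts on it by $\psi(ct/T')$ for some $t\in\Z_p$. If $p\mid t$, then $\bar n(p^{-1}T'\Z_p)$ fixes every $v_\theta$, and $\pi_p$ has smaller conductor. Thus $t$ is a unit, and we take $\kappa=T'/(tT)$.

Now $J_0$ is the kernel of $F:J\to\Delta\Z_p/K\Delta\Z_p$, and its $\chi_2$-eigenspace is $\C v_1$. As $\chi_2$ is a character of $J$, that line is $J$-stable. The character by which $J$ acts agrees with $\chi_2$ on $J_0$, so it is $\chi_\mu$ with $\mu\equiv2\pmod K$.
\end{proof}

Define $\phi(\delta)=\overline{\chi_\mu}(\tau\delta)$ for $\delta\in D_p^0$. Directly from the definitions, $\|\phi\|_2^2\asymp(K\Delta^2)^{-1}$ and
\begin{equation}\label{e:factor}
\overline{\chi_\mu}(\tau(t+\delta))=1_{K\Z_p}(t)\,\phi(\delta)\qquad(t\in\Q_p).
\end{equation}

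\begin{lemma}\label{l:coef}
The integral $\int\phi(h^{-1}\delta h)\overline{\phi(\delta)}\,d\delta$ equals $\|\phi\|_2^2\chi_{-2\mu}(j)$ if $h\in\Q_p^\times\{j,\Xi j\}$ with $j\in J$. It vanishes for all other $h\in\GL_2(\Q_p)$.
\end{lemma}
\begin{proof}
Conjugation by $\tau$ inverts $\chi_\mu$ and conjugation by $\Xi$ preserves it. Hence $\phi(j^{-1}\delta j)=\chi_{-2\mu}(j)\phi(\delta)$ and $\phi(\Xi^{-1}\delta\Xi)=\phi(\delta)$, which gives the first claim.

If $\phi(\delta)\ne0$, then $\delta^2=s^2$ for a unit $s$ with $j=s+\delta\tau\in J$, and $\delta=sj\tau j^{-1}$. So the integral vanishes unless $JhJ$ meets the normalizer of the diagonal torus. By the above equivariance we may take $h=a(y)$. Equivariance under $n(b)$ then forces $\psi(\mu b(1-y^{-1})/T)=1$ whenever $b,b/y\in K\Delta\Z_p$. Thus $y\in1+K\Z_p$ and $h\in J$.
\end{proof}

\begin{lemma}\label{l:ft}
We have $\int\chi_\mu(\gamma)\psi(\tr(\gamma\Xi^{-1}\eta)/T)\,d\gamma=cT^{-2}\chi_{-\mu}(\eta)$, with $|c|\asymp1$ independent of $\eta$.
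\end{lemma}
\begin{proof}
Write $\eta=\zeta+\tau\upsilon$ with $\zeta,\upsilon\in\Q_p[\Xi]$. The trace dual of $\oo$ is $(\Delta\Xi)^{-1}\oo$, so the integral over $K\tau\oo$ imposes $\upsilon\in K\oo$. What is left is a constant times
\[\int_{\oo^\times}\psi\big((\mu F(z)+\tr(z\Xi^{-1}\zeta))/T\big)\,dz.\]
Translating $z$ by $K^2\Z_p[\Xi]$ shows that this vanishes unless $\zeta\in\oo^\times$. In that case substitute $z\mapsto z/\zeta$. Plancherel's formula gives the size of $c$.
\end{proof}

For $\alpha,\beta\in p\Z_p$ put
\[\chi_\mu^{\alpha,\beta}([a,b,c,d])=\chi_\mu([ae^{-\alpha},be^{-\beta},ce^{\beta},de^{\alpha}]).\]
This depends only on $\alpha,\beta$ modulo $K$. Let $\mathcal T$ be the set of classes $\theta\bmod K$ with $\theta\equiv1\pmod p$. As $(\theta,\theta')$ runs over $\mathcal T^2$, the functions $\gamma\mapsto\chi_\mu(a_{\theta'}^{-1}\gamma a_\theta)$ run once over the $\chi_\mu^{\alpha,\beta}$. The next estimate is proved in Section \ref{s:local}.

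\begin{proposition}\label{p:key}
Let $\Lambda\subset D$ be a lattice. Suppose that $\iota(\gamma)=g_1\gamma g_2$, with $g_i\in\GL_2(\Q_p)$, maps $\Lambda\otimes\Z_p$ onto $\mathfrak A$. Let $w=e^{-\pi\|\cdot\|^2}$ for a Euclidean norm on $D_\infty$. Then for $0<B\le T^{1/2}$,
\[\sum_{\alpha,\beta\in p\Z/K\Z}\Big|\sum_{\gamma\in\Lambda}w(\gamma/B)\chi_\mu^{\alpha,\beta}(\iota\gamma)\Big|\lesssim_\Lambda KB^2,\]
uniformly in $\iota,\kappa,\mu$ and locally uniformly in the norm.
\end{proposition}

\section{The main global result}
\subsection{Statement and first reduction}
\begin{theorem}\label{t:main}
For $f$ as in Theorem A we have $\|f\|_\infty^2\lesssim TK^{-1/2}$.
\end{theorem}
By \eqref{e:par}, $TK^{-1/2}\asymp T^{723/904}$. Since $\frac{723}{3616}=\frac15-\frac1{18080}$, this is Theorem A.

Let $\pi$ be the automorphic representation of $G(\A)$ generated by $f$, and take $\kappa,\mu$ from Lemma \ref{l:vec}. Let $\varphi_\theta\in\pi$ be the unit vector obtained by replacing the newvector at $p$ with a positive multiple of $v_\theta$. By Cauchy--Schwarz and translation,
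\[\|f\|_\infty^2\le\sup_g\sum_\theta|\varphi_\theta(g)|^2\le p\sup_g A(g),\qquad A(g)=\sum_{\theta\in\mathcal T}|\varphi_\theta(g)|^2.\]
Fix $g$. By strong approximation we may assume that $g_p\in\GL_2(\Z_p)$, that $g_\infty$ lies in a fixed compact set, and that all other components are trivial.

As $\pi$ is self-dual, multiplicity one gives $\overline{\varphi_\theta}\in\pi$. This vector has the same invariance as $f$ away from $p$. It is fixed by $a(1+K\Z_p)$ and transforms under $n(K\Delta\Z_p)$ by $\psi(-b\theta/T)$. The Kirillov model shows that it is a multiple of $\varphi_{-\theta}$. Hence there are $c_\theta$ of modulus one such that
\[A(g)=\sum_{\theta\in\mathcal T}c_\theta\varphi_{-\theta}(g)\overline{\varphi_\theta(g)}.\]

\subsection{The quaternary theta series}
Put $\Phi_\infty(\gamma)=e^{-\pi\tr(\gamma\gamma^t)}$, $\Phi_\ell=1_{\OO_\ell}$ for $\ell\neq p$, and
\[\Phi_p(\gamma)=\sum_{\theta\in\mathcal T}c_\theta\overline{\chi_\mu}(\tau a_\theta^{-1}\gamma a_\theta).\]
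With $\Phi_{\rm f}$ the product over the finite places, define for $z=x+iy\in\HH$
\[\Theta(z)=y\sum_{\gamma\in D}\Phi_{\rm f}(g^{-1}\gamma g)\Phi_\infty(\sqrt y\,g^{-1}\gamma g)e^{2\pi ix\nr\gamma}.\]
Only elements of norm $m$ prime to $p$ occur. To the terms of norm $m$ we apply the pre-trace formula with the $m$th Hecke operator. The Selberg transform of $e^{-2\pi Y\cosh r}$ is $2Y^{-1/2}K_{it}(2\pi Y)$. We obtain, for a fixed $c>0$,
\begin{equation}\label{e:shimizu}
\Theta=c\vol(J)\sum_\sigma A_\sigma f_\sigma,\qquad f_\sigma(z)=\sqrt y\sum_{p\nmid m}\lambda_\sigma(m)K_{it_\sigma}(2\pi|m|y)e^{2\pi imx}.
\end{equation}
Here $\sigma$ runs over automorphic representations of $G(\A)$, and $\vol(J)A_\sigma=\sum_\varphi(\sigma(\Phi_p)\varphi)(g)\overline{\varphi(g)}$, summed over an orthonormal basis of the weight $0$ vectors fixed by all $\OO_\ell^\times$, $\ell\ne p$. One-dimensional $\sigma$ do not contribute, because $\chi_\mu$ is nontrivial on $n(K\Delta\Z_p)$. Lemma \ref{l:vec} and the relation $\pi_p(\tau)v_\theta=v_{-\theta}$ give $A_\pi=A(g)$.

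The form $f_\sigma$ is the Jacquet--Langlands newform of $\sigma$ with its coefficients at multiples of $p$ removed. The contributing $f_\sigma$ have a common level and are pairwise orthogonal. Their norms decay exponentially in $t_\sigma$, so \eqref{e:shimizu} converges in $L^2$, and
\begin{equation}\label{e:extract}
A(g)\|f_\pi\|_2^2\asymp T\Delta\,|\langle\Theta,f_\pi\rangle|.
\end{equation}

For odd $\ell$ we have $\OO_\ell=\Z_\ell\oplus(\OO_\ell\cap D^0_\ell)$, while the corresponding sublattice of $\OO_2$ has index two. By \eqref{e:factor},
\[\Theta=\vartheta_0\Theta_0+\vartheta_1\Theta_1,\qquad\vartheta_j(z)=y^{1/4}\sum_{t\in K(\Z+j/2)}e^{2\pi it^2z}.\]
Here $\Theta_j$ is the ternary theta series, at the point $g$, of the Schwartz function $\otimes_v\phi_v$ on $D^0(\A)$ given by $\phi_v=\Phi_v|_{D_v^0}$ for $v\ne2$ and $\phi_2(\delta)=\Phi_2(\delta+j/2)$.

\begin{lemma}\label{l:rs}
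We have $1\lesssim\|f_\pi\|_2$ and $\|\vartheta_jf_\pi\|_2\lesssim K^{-1/2}$.
\end{lemma}
\begin{proof}
The function $K(|\vartheta_0|^2+|\vartheta_1|^2)(z/K^2)$ is independent of $K$, invariant under $\SL_2(\Z)$, and $O(y^{1/2})$ for $y\geq1/2$. Hence $|\vartheta_j(z)|^2\ll K^{-1}\mathrm{Eis}(K^2z,1+\eps)$, where $\mathrm{Eis}$ is the Eisenstein series of level one. Unfolding adelically, the integral of $|f_\pi(z)|^2\mathrm{Eis}(K^2z,1+\eps)$ is a fixed constant times
\[\prod_v\int\!\!\int|W_v(a(y)k)|^2|y|_v^\eps\,d^\times y\,dk.\]
Here $k$ runs over the standard maximal compact subgroup. The $W_v$ are the normalized Whittaker newvectors, except that $W_p$ is translated by $a(K^{\pm2})$. So $W_p$ is fixed by the principal congruence subgroup of level $p^nK^2$, and $W_p(a(y)k)=0$ for $|y|_p>p^nK^2$. By invariance of the Kirillov norm, the factor at $p$ is $\ll(p^nK^2)^\eps$. The other factors contribute $\ll\zeta(1+\eps)L(1+\eps,\pi,\mathrm{Ad})\lesssim1$ by \cite{Iw}. This proves the second bound. Taking the residue at $\eps=0$ gives $\|f_\pi\|_2^2\asymp L(1,\pi,\mathrm{Ad})$, which is $\gg T^{-\eps}$ by \cite{HL}.
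\end{proof}

By \eqref{e:extract} and Cauchy--Schwarz, $A(g)\lesssim T\Delta K^{-1/2}\max_j\|\Theta_j\|_2$. Theorem \ref{t:main} is therefore reduced to
\begin{equation}\label{e:ternary}
\|\Theta_j\|_2^2\lesssim\Delta^{-2}.
\end{equation}

\subsection{The ternary theta series}
Let $S$ consist of $\infty$ and the primes dividing $2pd_D$. Put $k_v(h)=\int\phi_v(h^{-1}\delta h)\overline{\phi_v(\delta)}\,d\delta$ and $k_S=\prod_{v\in S}k_v$. We use the Rallis inner product formula in the following form \cite[\S3.7.2]{N2}; see also \cite{GQT}. Let $\varphi_1,\varphi_2$ be unramified outside $S$ and lie in infinite-dimensional automorphic representations $\sigma_1,\sigma_2$ of $G(\A)$. Their integrals against the ternary theta kernel are orthogonal if $\sigma_1\ne\sigma_2$. If $\sigma_1=\sigma_2=\sigma$, their inner product is
\[c_SL^S(\tfrac12,\sigma)\int_{G_S}k_S(h)\langle\sigma(h)\varphi_1,\varphi_2\rangle\,dh,\]
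where $c_S>0$ depends only on $D$, $S$ and the measures.

The function $\phi_p$ is a sum of eigenvectors for $n(K\Delta\Z_p)$ with nontrivial characters. Thus our theta kernel is orthogonal to the characters of $G(\A)$, and it is cuspidal in the metaplectic variable because $D^0$ is anisotropic. Expanding it spectrally in $g$ gives
\begin{equation}\label{e:rallis}
\|\Theta_j\|_2^2=c_S\sum_\sigma L^S(\tfrac12,\sigma)\sum_\varphi(\sigma(k_S)\varphi)(g)\overline{\varphi(g)}.
\end{equation}

For each $v\in S$ there is a Schwartz function $\Upsilon_v$ on $D_v$ with $k_v(h)=\int\Upsilon_v(th)|\nr(th)|_v\,d^\times t$. Indeed, $k_\infty(h)$ is proportional to $|\det h|/\tr(hh^t)$, and $k_\ell$ is constant for $\ell\mid d_D$. If $2\nmid d_D$, then $k_2$ is bi-$\OO_2^\times$-invariant and $k_2(a(2^m))=2^{-|m|}k_2(1)$. At all these places a fixed multiple of $\Phi_v$ works. At $p$, Lemma \ref{l:coef} lets us take
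\[\Upsilon_p(h)=\|\phi\|_2^2\sum_{\theta,\theta'\in\mathcal T}c_\theta\overline{c_{\theta'}}\Big(\chi_{-2\mu}(a_{\theta'}^{-1}ha_\theta)+|\kappa|_p^{-1}\chi_{-2\mu}(\Xi^{-1}a_{\theta'}^{-1}ha_\theta)\Big).\]
Put $\Upsilon_\ell=\Phi_\ell$ outside $S$, and consider the Godement--Jacquet kernel \cite{GJ}
\[\int_{\Q^\times\bs\A^\times}\sum_{\gamma\in D^\times}\Upsilon(tg^{-1}\gamma g')\,|t^2\nr(g^{-1}g')|^{s+1/2}\,d^\times t.\]
Both $\Upsilon$ and its Fourier transform vanish at $0$. By Poisson summation the kernel is entire in $s$ and smooth in $(g,g')$. For large $\Re s$ it acts on the vectors of $\sigma$ that are unramified outside $S$ as $L^S(s,\sigma)$ times the local zeta integrals at $S$. Those integrals converge for $\Re s\ge1/2$, and their product at $s=1/2$ is $\sigma(k_S)$. So \eqref{e:rallis} is the spectral expansion of the kernel at $s=1/2$, $g'=g$, up to a fixed constant. That is,
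\[\|\Theta_j\|_2^2=c\int_0^\infty\frac{\Sigma(B)}{B^2}\frac{dB}B,\qquad\Sigma(B)=\sum_{\gamma\in D}\Upsilon_{\rm f}(g^{-1}\gamma g)\Phi_\infty(g^{-1}\gamma g/B).\]

Since $\Xi$ normalizes the diagonal torus, Proposition \ref{p:key} applies to both terms of $\Upsilon_p$. It gives $\Sigma(B)\lesssim\|\phi\|_2^2KB^2$ for $B\le T^{1/2}$. For $B\ge T^{1/2}$, Poisson summation and Lemma \ref{l:ft} turn $\Sigma(B)$ into $O(B^4T^{-2})$ times sums of the same kind of length $T/B$, so the same bound holds. All lattices that arise lie in a finite set depending only on $\OO$ and $p$. The ranges $B<T^{-1}$ and $B>T^2$ are negligible by the decay of the Gaussian. As $\|\phi\|_2^2K\asymp\Delta^{-2}$, we obtain \eqref{e:ternary}. This proves Theorem \ref{t:main}, given Proposition \ref{p:key}.

\section{Differencing and $p$-adic stationary phase}\label{s:local}
In this section we prove Proposition \ref{p:key}. We suppress $\iota$. Comparing volumes shows that $|\det\gamma|_p\asymp|\nr\gamma|_p$.

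\subsection{A stationary phase bound}
For a coset $\Omega=y_0+\mathcal L$ of a lattice in $\Q_p^k$, put $\Omega^+=y_0+\mathcal L\otimes\OO_{\C_p}$.

\begin{lemma}\label{l:sp}
Let $\Psi$ be a power series over $\Q_p$ converging on $\Omega^+$, and let $q$ be a power of $p$. Suppose that for some $\lambda_i>0$ we have $|\partial_i\partial_j\Psi|_p\ll\lambda_i\lambda_j$ on $\Omega^+$, and $|\det(\partial_i\partial_j\Psi)|_p\gg\prod\lambda_i^2$ on $\Omega$. Then $\Psi$ has $O(1)$ critical points in $\Omega$, and
\[\int_\Omega\psi(\Psi/q)\ll q^{-k/2}\prod\lambda_i^{-1}.\]
\end{lemma}
\begin{proof}
Rescale so that $\lambda_i\asymp1$. Cut $\Omega$ into cosets of $p^c\mathcal L$, with $c$ a large constant. On each coset Cauchy's estimates give
\[\Psi(y+t)=\Psi(y)+\nabla\Psi(y)t+O_p(|t|_p^2),\qquad|\nabla\Psi(y+t)-\nabla\Psi(y)|_p\gg|t|_p.\]
The first claim follows. Let $\mathcal B$ be a ball about $0$ whose radius is a small constant times $q^{-1/2}$, and let $\mathcal B'=\mathcal B\cap p^c\mathcal L$. Averaging over $t\in\mathcal B'$ confines $\nabla\Psi(y)$ to $q$ times the dual lattice of $\mathcal B'$. This is a union of $[\mathcal B:\mathcal B']$ balls of radius $\asymp q^{-1/2}$. The preimage of each has measure $\ll\vol(\mathcal B')$, so the integral is $\ll\vol(\mathcal B)$.
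\end{proof}

\subsection{Differencing}
For $\gamma=[a,b,c,d]$ put
\[\gamma_1=\tfrac12(ae^{-\alpha}+de^\alpha),\qquad\gamma_2=\tfrac12(be^{-\beta}+ce^\beta),\]
and let primes denote derivatives in $\alpha$ or $\beta$, so that $\gamma_i''=\gamma_i$. For fixed $\alpha,\beta$, the forms $\gamma_1,\gamma_1',\gamma_2,\gamma_2'$ are coordinates on $\mathfrak A$. The pairings $\langle\xi,\gamma\rangle_i=\xi_i\gamma_i-\xi_i'\gamma_i'$ do not depend on $\alpha,\beta$, and $\det\gamma=\langle\gamma,\gamma\rangle_1-\kappa\langle\gamma,\gamma\rangle_2$. We have $\chi_\mu^{\alpha,\beta}(\gamma)=\psi(\mu F(\gamma_1,\gamma_2)/T)$ on the support, which is given by
\[p\nmid\gamma_1,\qquad\Delta\mid\gamma_2,\qquad K\mid\gamma_1',\qquad K\Delta\mid\gamma_2'.\]
We often use the following fact. For a power $m$ of $p$, the set $\{\alpha:m\mid\gamma_1'\}$ is empty or a ball of measure at most $\gcd(a,d)/m$. The same holds for $\gamma_2'$ with $\gcd(b,c)$.

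Each $\gamma$ lies in the support for at most $K$ pairs $(\alpha,\beta)$, which settles the case $B<1$. More precisely, if $\gcd(b,c,K\Delta)=m$, there are at most $m/\Delta$ such pairs. By Lemma \ref{l:count}, these $\gamma$ contribute $\lesssim B^2(1+B/m)^2m/\Delta$. This is acceptable if $m\ge B^2/(K\Delta)$.

Split the remaining terms into $O(\log T)$ parts. In each part, $(\gamma_1,\gamma_2)$ is restricted to a box
\[\mathcal R=(r_1^0+p\Z_p)\times R(r_2^0+p\Z_p),\qquad r_i^0\in\Z_p^\times,\qquad\Delta\le R<B^2/(K\Delta)\le K.\]
Fix one part and call its contribution $\Sigma_{\mathcal R}$. Choose a power $Q\asymp\Delta^{3/2}$ of $p$, and put
\[H=\frac KQ\asymp\rho\Delta^{1/2},\qquad q=\frac TQ=KH\Delta\asymp\rho^2\Delta^{7/2},\qquad Y=\frac BQ,\qquad Z=\frac qB,\qquad\omega=\frac\Delta R+\frac\Delta Q.\]
Then
\begin{equation}\label{e:ranges}
(\rho R)^{1/2}\ll Y\ll\rho\Delta\ll Z,\qquad YZ\asymp\rho^2\Delta^2,\qquad\Big(\frac Z{H\Delta}\Big)^2\le\frac{\rho\Delta}R\le\rho.
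\end{equation}

For each $(\alpha,\beta)$ the sum meets $\ll Q(1+Q/R)\asymp\omega\Delta^2$ classes modulo $2Q\Lambda$. Apply Cauchy--Schwarz over $\alpha$, $\beta$ and these classes, and write the two resulting variables as $\gamma\pm Qh$. We get
\[\Sigma_{\mathcal R}^2\ll\omega K^2\Delta^2\sum_{h\in\Lambda}w(h/Y)^2|C(h)|,\qquad C(h)=\sum_{\alpha,\beta}\sum_\gamma w(\gamma/B)^2\chi_\mu^{\alpha,\beta}(\gamma+Qh)\overline{\chi_\mu^{\alpha,\beta}}(\gamma-Qh),\]
with both $\gamma\pm Qh$ restricted to $\mathcal R$. Since $R\le B$, the count above gives $C(0)\lesssim B^4/\Delta^2$, which is acceptable.

The summand of $C(h)$ is supported where $(\gamma_1,\gamma_2)\in\mathcal R$, $K\mid\gamma_1'$, $K\Delta\mid\gamma_2'$, $H\mid h_1'$, $H\Delta\mid h_2'$ and $pR\mid Qh_2$. Given $H\Delta\mid h_2'$, the last condition depends on $h$ alone, and $C(h)=0$ if it fails. Otherwise we apply Poisson summation modulo $q$, identifying $\Lambda^*\otimes\Z_p$ with $\mathfrak A$ through $2\mu(\langle\,,\rangle_1+\langle\,,\rangle_2)$. Integrate out $\gamma_1',\gamma_2'$, and write the sum over $\alpha,\beta$ as $K^2$ times an integral. For a Gaussian $w^*$ we find
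\[|C(h)|\ll\frac{B^4}\Delta\mathcal S(h),\qquad\mathcal S(h)=\Big|\sum_{\xi\in\Lambda^*}w^*(\xi/Z)I(h,\xi)\Big|,\qquad I(h,\xi)=\int_\Omega\psi(2\mu\Psi/q).\]
The variables of integration are $(r_1,r_2,\alpha,\beta)$, and
\begin{align*}
\Omega&=\Omega(\xi)=\mathcal R\times\{\alpha\in p\Z_p:H\mid h_1',\ H\Delta\mid\xi_1'\}\times\{\beta\in p\Z_p:H\Delta\mid h_2',\ H\mid\xi_2'\},\\
\Psi&=\frac{F(r_1+Qh_1,r_2+Qh_2)-F(r_1-Qh_1,r_2-Qh_2)}{2Q}-\xi_1r_1-\xi_2r_2.
\end{align*}
Only $\|h\|\lesssim Y$ and $\|\xi\|\lesssim Z$ matter, and it remains to prove
\begin{equation}\label{e:goal}
\omega\sum_{0<\|h\|\lesssim Y}\mathcal S(h)\lesssim\Delta^{-1}.
\end{equation}

\subsection{The phase and the support}
We discard those $h$ for which $\Omega$ is always empty. To $h=[a,b,c,d]$ attach the following powers of $p$:
\[u_1=\gcd(a,d,H\Delta),\quad u_2=\gcd(b,c,H\Delta),\quad u=\min(u_1,u_2),\quad U=\min(u_2,Ru_1),\quad u_1^*=\min(u_1,H).\]
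Define $\nu$ by $|\det h|_p=(u^2\nu)^{-1}$. Note that $u\lesssim Y$. There are $\lesssim1$ choices for these invariants, and we fix them. If $u<H$, the conditions defining $\Omega$ show that $\nu\le p$, unless $u_1=u_2$ and $\kappa$ is a square. By Lemma \ref{l:count}, the number of $h$ is
\begin{equation}\label{e:hcount}
\lesssim(1+Y/u_1)^2(1+Y/u_2)^2,\qquad\text{with an additional factor }\nu^{-1}\text{ if }u<H.
\end{equation}

On balls of a fixed radius about points of $\Omega$, and together with derivatives,
\begin{equation}\label{e:approx}
\Psi=\frac{h_2r_1-h_1r_2}{r_1^2-\kappa r_2^2}-\xi_1r_1-\xi_2r_2+O_p(\Delta^{-3}).
\end{equation}
On $\Omega^+$ we have $|h_2|_p,|h_1r_2|_p\le1/U$. With errors $O_p(1/U\Delta)$ in the first two lines, it follows that
\begin{equation}\label{e:der}
\begin{gathered}
\Psi_{r_1}=\frac{2h_1r_2-h_2r_1}{r_1^3}-\xi_1,\qquad\Psi_{r_1r_1}=\frac{2h_2r_1-6h_1r_2}{r_1^4},\\
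\Psi_{\alpha\alpha}=-\frac{h_1r_2}{r_1^2}-\xi_1r_1,\qquad\Psi_{\beta\beta}=\frac{h_2}{r_1}-\xi_2r_2,\\
\Psi_{r_2}=-h_1/r_1^2-\xi_2+O_p(1/u\Delta),\qquad\Psi_{r_1r_2}=O_p(1/u),\qquad\Psi_{r_2r_2}=O_p(1/U),\\
\Psi_{r_1\alpha},\Psi_{r_1\beta},\Psi_{\alpha\beta}=O_p(1/H\Delta),\qquad\Psi_{r_2\alpha},\Psi_{r_2\beta}=O_p(1/H).
\end{gathered}
\end{equation}
Put $h_\pm=h_1\pm\sqrt\kappa h_2$. In the coordinates $r_\pm$, the Hessian in $r$ is exactly diagonal, with entries
\begin{equation}\label{e:radial}
\pm\kappa^{-1/2}h_\pm r_\pm(r_\pm^2-Q^2h_\pm^2)^{-2}.
\end{equation}
Apply Lemma \ref{l:sp} in these coordinates if $\kappa$ is a square, and in $r_1,r_2$ otherwise. For fixed $\alpha,\beta$ we obtain
\begin{equation}\label{e:radbound}
\int_{\mathcal R}\psi(2\mu\Psi/q)\,dr\ll q^{-1}\min\big(q,|h_1^2-\kappa h_2^2|_p^{-1/2}\big).
\end{equation}
Next translate $r_1$ by multiples of a power of $p$ of size $q/U$, and separately translate $r$ by multiples of $q/\Delta$. This shows that the integral in \eqref{e:radbound} vanishes unless
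\begin{equation}\label{e:supp}
\xi_1=O_p(1/U),\qquad(\xi_1,\xi_2)\equiv-r_1^{-2}(h_2,h_1)\pmod\Delta\quad\text{for some unit }r_1.
\end{equation}
Call $\xi$ \emph{admissible} if \eqref{e:supp} holds at some point of $\Omega(\xi)$. This is the case whenever $I(h,\xi)\neq0$, or $\Psi$ has a critical point in $\Omega(\xi)$. Admissible $\xi$ are divisible by $\min(u,H)$, and satisfy $\xi_1,\xi_1'=O_p(1/U)$ for all $\alpha$. Put $\ell_h(\xi)=\langle h,\xi\rangle_1-\langle h,\xi\rangle_2$.

\begin{lemma}\label{l:xi}
Suppose $u<H$. Then $u\Delta\mid\ell_h(\xi)$ for admissible $\xi$, and the number of admissible $\xi$ with $\|\xi\|\lesssim Z$ is
\[\lesssim\frac{Z^4}{u\Delta m_1m_2},\qquad m_1=\min\Big(Z,H\Delta,\frac{UH}{u_1^*}\Big),\quad m_2=\min\Big(H,\frac{uH\Delta}{u_2}\Big).\]
\end{lemma}
\begin{proof}
The divisibility follows from \eqref{e:supp} and $H^2\Delta\mid h_i'\xi_i'$. Fix $\alpha_0,\beta_0$ with $H\mid h_1'(\alpha_0)$ and $H\Delta\mid h_2'(\beta_0)$. On $\Omega$ we have $|\alpha-\alpha_0|_p\le u_1^*/H$ and $|\beta-\beta_0|_p\le u_2/(H\Delta)$. Since $\xi_i''=\xi_i$, this gives $\xi_1'(\alpha_0)=O_p(1/m_1)$ and $\xi_2'(\beta_0)=O_p(1/m_2)$. One of $h_1(\alpha_0)/u$, $h_2(\beta_0)/u$ is a unit. So $\xi_1'(\alpha_0)$, $\xi_2'(\beta_0)$, $\ell_h(\xi)/u$ extend to a system of coordinates, whose fourth member is divisible by $u$. Now use Lemma \ref{l:count}.
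\end{proof}

\subsection{Estimates without cancellation in $\xi$}
Let $C$ be a sufficiently large constant. In each case below we exclude the preceding ones.

\medskip
\textbf{Case I: $U\ge H\Delta/C^2$.} Here $u=u_1$, and there are $\lesssim(Y/u)^2$ values of $h$. For fixed $\alpha,\beta$, the conditions \eqref{e:supp} and those defining $\Omega$ leave
\[\lesssim(1+\rho\Delta/R)\frac{Z^2}{H\min(u,H)}\]
values of $\xi$, by \eqref{e:ranges}. The integral of the right side of \eqref{e:radbound} over $\{\alpha:H\mid h_1'\}$ is $\lesssim u\min(u,H)/(qH)$. Indeed, either $|h_1|_p=1/u>|h_2|_p$ throughout, or $u\ge H$ and $\alpha\mapsto h_1/u$ is an isometry. In the latter case use $\int_{\Z_p}\min(q,|t^2-c|_p^{-1/2})dt\ll\log q$. Since $Ru\gg H\Delta$, the contribution to \eqref{e:goal} is
\[\lesssim\omega\Big(1+\frac{\rho\Delta}R\Big)\frac{Y^2Z^2}{uH^2q}\ll\Big(\frac{\rho\Delta}{Ru}+\frac\Delta Q\Big)\Delta^{-1/2}\ll\Delta^{-1}.\]

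For the other cases, let $\xi$ be admissible. Cut $\Omega$ into $O(1)$ boxes, on each of which $\Psi_{r_1},\Psi_{\alpha\alpha},\Psi_{\beta\beta}$ vary by at most $p^{-3}/U$, and $\Psi_{r_2}$ by at most $p^{-3}/\min(u,H)$. Translating $r_1$ or $r_2$ shows that a box contributes nothing unless $|\Psi_{r_1}|_p\le p^{-3}/U$ and $|\Psi_{r_2}|_p\le p^{-3}/\min(u,H)$ on it. On the remaining boxes, \eqref{e:der} gives, with errors at most $p^{-3}/U$,
\begin{equation}\label{e:ang}
\Psi_{\alpha\alpha}=\frac{h_2r_1-3h_1r_2}{r_1^2},\qquad\Psi_{\beta\beta}=\frac{h_2r_1+h_1r_2}{r_1^2}.
\end{equation}

\textbf{Case II: $u^2\nu\ge H^2/C^2$.} Either $u_2\le u_1$ or $u_1\ge H/C$, so $U=u_2\le Ru_1/C$. The Hessian in $(r_1,\alpha,\beta)$ has diagonal entries of size $1/U$ and smaller off-diagonal entries. Lemma \ref{l:sp}, applied for each $r_2$, gives $I\ll\Delta^{-1}(u_2/q)^{3/2}$.

If $u<H/(pC)$, then $u_1=u_2$ and $m_1=m_2=H$. By \eqref{e:hcount} and Lemma \ref{l:xi}, the contribution is
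\[\lesssim\frac{Y^4Z^4}{\Delta^2H^4q^{3/2}}\asymp\rho\Delta^{-5/4}.\]
If $u\gg H$, there are $\lesssim(Y/H)^2(1+Y/u_2)^2$ values of $h$ and $\lesssim(Z/H)^2(1+Z/u_2)^2$ admissible $\xi$. The resulting bound is a convex function of $\log u_2$. At both endpoints $u_2\asymp H$ and $u_2=H\Delta$ it is $\lesssim\Delta^{-3/2}$.

\medskip
From now on $u<H/C$ and $|h_1^2-\kappa h_2^2|_p=(u^2\nu)^{-1}$ on $\Omega^+$. In Lemma \ref{l:sp} we give $\alpha$ and $\beta$ the weight $U^{-1/2}$. If $\nu\le p$, we give $r_1,r_2$ the weights $U^{-1/2}$ and $U^{1/2}/u$. If $\nu>p$, then $U=u$, and we use the coordinates $r_\pm$ with weights $|h_\pm|_p^{1/2}$. By \eqref{e:der} and \eqref{e:radial}, the upper bounds in the lemma hold, and the $r$-block satisfies the determinant condition. Entries linking different blocks among $r$, $\alpha$, $\beta$ are $O_p(\lambda_i\lambda_j/C)$, so they do not affect the determinant conditions below.

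\medskip
\textbf{Case III: $p^{-1}\le u_2/(Ru_1)\le p$.} Here $u=u_1$. On each box, one of the quantities \eqref{e:ang} has size $\asymp1/U$. We apply Lemma \ref{l:sp} to $r$ and that variable. The other variable ranges over a set of measure at most $u/H$, because $|h_1|_p=|\xi_2|_p=1/u$. Hence $I\ll q^{-3/2}u^2U^{1/2}/H$. Moreover
\[m_1\gg Z\rho^{-1/2},\qquad m_2\asymp H\Delta/R,\qquad\omega R\ll\rho\Delta,\qquad U\ll uY^2,\]
and there are $\lesssim\rho^3(Y/u)^2$ values of $h$. The contribution is
\[\lesssim\rho^{9/2}\frac{Y^3Z^3}{\Delta H^2q^{3/2}}\asymp\rho^{11/2}\Delta^{-5/4}.\]

\textbf{Case IV: all other $h$.} Both quantities \eqref{e:ang} have size $\asymp1/U$. The full Hessian determinant has size $\asymp1/\dd$, where $\dd=U^2u^2\nu$, and $I\ll q^{-2}\dd^{1/2}$. As $Y^4Z^4/(H^2q^2)\asymp\rho^2$, Lemma \ref{l:xi} gives
\begin{equation}\label{e:base}
\mathcal S(h)\lesssim\mathcal S_0:=\frac{\rho^2}{\Delta Y^4}\,\nu^{1/2}\,\frac{UH}{m_1}\,\frac H{m_2}.
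\end{equation}

Suppose first that $u_2>\Delta^{1/2}$. There are $\lesssim\rho Y^4\nu^{-1}(u_1^*)^{-2}(u_2^{-2}+Y^{-2})$ values of $h$. We also have
\[\frac{UH}{m_1}\ll u_1^*+\frac{\rho^{1/2}UH}Z,\qquad\frac H{m_2}\le1+\frac{u_2}\Delta,\qquad\frac{\omega U}{u_1^*}\le\omega\min(u_2,R)\ll\min(u_2,\rho\Delta).\]
Using $u_2\le H\Delta$ and \eqref{e:ranges}, we bound the contribution by
\[\lesssim\frac{\rho^3}\Delta\Big(\frac1{u_2^2}+\frac1{Y^2}\Big)\Big(1+\frac{u_2}\Delta+\frac{\rho^{1/2}u_2Y}{\Delta^{3/2}}\Big)\ll\rho^4\Delta^{-3/2}.\]

If $u_2\le\Delta^{1/2}$, then $U=u_2$, $m_1\asymp UH/u_1^*$ and $m_2=H$. Now \eqref{e:hcount} gives
\begin{equation}\label{e:main}
\omega\sum_h\mathcal S_0\lesssim\frac{\rho^2}\Delta\Big(\frac1E+\frac1{\Delta^{1/2}}\Big),\qquad E=\frac R\Delta\,u_1u_2^2\nu^{1/2}.
\end{equation}
By \eqref{e:par}, every bound in this subsection is acceptable for \eqref{e:goal}, except \eqref{e:main} when $E\le\rho^2$.

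\subsection{Cancellation in the dual sum}
Assume that we are in this last situation. Then $U\le E$ and $\dd\le E^2\le\rho^4$. We must save a further factor $\rho^2/E$.

\subsubsection*{Irregular shifts}
Choose a power $M\asymp\Delta^{1/4}$ of $p$, and let $\mathcal M_h=\{\eta\in\Lambda^*:M\mid\ell_h(\eta)\}$. Call $h$ \emph{irregular} if the dual of $\mathcal M_h$ has a nonzero vector of length at most $(\rho M^{1/4})^{-1}$. Such a vector is $y/M$, where $y\in\Lambda$ and $y\equiv kh^\dagger\pmod M$ for some $k$. Here $h\mapsto h^\dagger$ is a fixed automorphism of $\Lambda/M\Lambda$.

Given $m=\gcd(k,M)$, there are $\ll M^3(\rho m)^{-4}$ choices of $y$ and at most $M/m$ choices of $k$. These determine $h$ modulo $M/m$. As $M\ll Y$, there are $\lesssim Y^4\rho^{-4}$ irregular $h$. Since $\mathcal S_0\ll\rho^2E/(\Delta Y^4)$, they contribute $\lesssim\Delta^{-1}$.

Fix any other $h$. By Mahler's transference theorem, $\mathcal M_h$ has a basis of vectors of length $\ll\rho M^{1/4}$. In view of \eqref{e:main}, it suffices to show that
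\begin{equation}\label{e:save}
\mathcal S(h)\lesssim E\rho^{-2}\mathcal S_0.
\end{equation}

\subsubsection*{Evaluation of the integral}
Only points with $\nabla\Psi=O_p(q^{-1/2})$ contribute to $I(h,\xi)$, and the inverse Hessian at these points is $O_p(\dd)$. By Hensel's lemma each is within $O(\dd q^{-1/2})$ of a critical point. Balls of that radius about points of $\Omega$ lie in $\Omega$, since $q^{1/2}/(H\Delta)\asymp\Delta^{1/4}$. On these balls $\Psi$ is quadratic modulo $q$. Therefore
\begin{equation}\label{e:exact}
I(h,\xi)=\sum_y\mathfrak g(\xi,y)\,\psi(2\mu\Psi(y)/q),
\end{equation}
summed over the $O(1)$ critical points $y\in\Omega(\xi)$. The Gauss integral $\mathfrak g(\xi,y)$ is $\ll q^{-2}\dd^{1/2}$. It depends only on the Hessian modulo a power of $p$ of size $\dd^2$.

By the implicit function theorem, $y$ continues analytically to a critical point for $\xi+\zeta$ when $|\zeta|_p\le c\dd^{-2}$, and it moves by $O_p(\dd|\zeta|_p)$. Expand the critical value as $V(\zeta)=\sum_kV_k(\zeta)$, with $V_k$ homogeneous of degree $k$. On this ball $V=O_p(1)$. Also $\nabla V$, which equals $\partial_\xi\Psi$ at the critical point, varies by $O_p(1/\dd)$. Cauchy's estimates bound the coefficients by
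\begin{equation}\label{e:V}
|V_k|_p\ll(\dd^2/c)^k,\qquad|V_4|_p\ll\dd^5.
\end{equation}

We also need a lower bound for $V_4$. The main term of \eqref{e:approx} is multiplied by $t$ under $(r,\xi)\mapsto(r/t,t^2\xi)$. Hence $V(s\xi)=(1+s)^{1/2}V(0)+O_p(\Delta^{-3})$, and
\[V_4(\xi)=-\tfrac5{128}V(0)+O_p(\dd^8\Delta^{-3}).\]
Euler's identity gives $V(0)=2(h_2r_1-h_1r_2)/(r_1^2-\kappa r_2^2)+O_p(\Delta^{-3})$, which has size $1/U$. Since $\xi\in\mathcal M_h$, the form $V_4$ has a coefficient $\gg1/U$ in our basis of $\mathcal M_h$. So some combination $\eta$ of the basis vectors, with coefficients in $\{0,\dots,4\}$, satisfies
\begin{equation}\label{e:eta}
\|\eta\|\ll\rho\Delta^{1/16},\qquad|V_4(\eta)|_p\ge c'/U,
\end{equation}
where $c'>0$ is fixed. We take the first such combination in a fixed ordering.

\subsubsection*{Progressions of critical points}
Let $P$ be a power of $p$ that is a large constant times $E^4\Delta/M$. We claim that for $\zeta\in P\mathcal M_h$ the continued critical point lies in $\Omega(\xi+\zeta)$.

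The point moves by $O_p(\dd/P)=O_p(\Delta^{-3/4})$. This preserves the conditions modulo $p$, as well as $H\mid h_1'$ and $H\mid\xi_2'$. Next we use the equations $\nabla\Psi=0$. With $N_r=r_1^2-\kappa r_2^2$, and up to errors $O_p(\Delta^{-3})$, they give
\[h_1\xi_1-h_2\xi_2=\frac{2r_1r_2(h_1^2-\kappa h_2^2)}{N_r^2},\qquad\xi_1'=-\frac{r_2h_1'}{r_1N_r},\qquad h_2'=\frac{r_2N_r\xi_2'}{r_1}.\]
These hold for $\xi+\zeta$ as well as for $\xi$. In both cases, therefore,
\[\ell_h\in2r_2r_1^{-3}\det(h)(1+p\Z_p)+O_p(\Delta^{-3}).\]
Now $\ell_h(\zeta)$ is divisible by $PM$, and hence by $pRu^2\nu$. So $r_2$ is unchanged modulo $pR$. The last two critical equations then give $H\Delta\mid\xi_1'$ and $H\Delta\mid h_2'$ at the new point, which proves the claim.

Thus $P\mathcal M_h$ acts on the set of pairs $(\xi,y)$ occurring in \eqref{e:exact}. Along an orbit the Hessian changes by $O_p(\dd/P)$, and $V_4$ changes by $O_p(\dd^7/P)$. By \eqref{e:par} these amounts are $o(\dd^{-2})$ and $o(1/U)$ respectively. So $\mathfrak g$ and the vector $\eta$ are constant on each orbit.

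\subsubsection*{Weyl's inequality}
Consider the progression $\xi+mP\eta$, $m\in\Z$. By \eqref{e:V} we have $V_k(P\eta)=O_p((M/\Delta)^k)$, which is divisible by $q$ for $k\ge5$. The phase in \eqref{e:exact} is therefore a polynomial of degree four in $m$, modulo $1$. By \eqref{e:V} and \eqref{e:eta}, its leading coefficient has exact denominator $q_0$, where
\[\rho^2\Delta^{1/2}E^{-17}\ll q_0\ll\rho^2\Delta^{1/2}E^{-6}.\]
Put $X=\lfloor\Delta^{3/16}E^{-4}\rfloor$, so that $XP\|\eta\|\ll\rho\Delta\ll Z$. Weyl's inequality \cite[Lemma 2.4]{Va} bounds the exponential sum over any interval of length at most $X$ by
\[X^{1+\eps}\big(X^{-1}+q_0^{-1}+q_0X^{-4}\big)^{1/8}.\]
For $1\le E\le\rho^2$, the three terms in parentheses are $\ll(E/\rho^2)^8$. This uses, respectively,
\[\rho^{16}\ll\Delta^{3/16},\qquad\rho^{32}\ll\Delta^{1/2},\qquad\rho^{22}\ll\Delta^{1/4},\]
all of which follow from \eqref{e:par}.

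Finally, insert \eqref{e:exact} into $\mathcal S(h)$, average each orbit over the shifts $mP\eta$ with $1\le m\le X$, and remove $w^*$ by partial summation. Every $\xi$ that occurs is admissible, so we gain the factor $E/\rho^2$ over \eqref{e:base}. This is \eqref{e:save}. It completes the proof of \eqref{e:goal}, of Proposition \ref{p:key}, and of Theorem A. \qed

\end{document}
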